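\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\co}{\colon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\smin}{\smallsetminus}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\config}{\mathsf{con}}
\newcommand{\fin}{\mathsf{Fin}}
\newcommand{\disk}{\mathsf{Disk}}
\newcommand{\fact}{\mathsf{Fact}}
\newcommand{\map}{\textup{map}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\st}{\textup{st}}
\newcommand{\fr}{\textup{fr}}
\newcommand{\End}{\textup{End}}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
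\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}

\begin{document}

\title{Configuration categories and embeddings of polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite simplicial complex of dimension at most $n-3$ embeds in $\RR^n$ if and only if its configuration category admits a derived map to that of $\RR^n$. In contrast to the Haefliger--Weber criterion, this holds without a metastable range assumption. The proof uses products with tori.
\end{abstract}
\maketitle

Every topological space $X$ has a configuration category $\config(X)$; see \cite{BW18}. An object is an injective map $x\co\{1,\dots,j\}\to X$, where $j\ge0$. A morphism from $x$ to $y$ consists of a map $f$ between the index sets and a Moore path in $X^j$ from $x$ to $yf$, along which coordinates that have met stay together. We regard $\config(X)$ as a simplicial space over the nerve of $\fin$, the category of finite sets. An injective continuous map $X\to X'$ induces a map $\config(X)\to\config(X')$ over $\fin$.

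Boavida de Brito and Weiss use these categories to describe spaces of embeddings of manifolds, and in \cite{BWprod} they determine the configuration category of a product. Here we use products to treat sources that are not manifolds.

The problem is the classical one of deciding whether a finite $k$-dimensional complex $K$ embeds in $\RR^n$. An embedding gives an equivariant map from the space of pairs of distinct points of $K$ to $S^{n-1}$. In the metastable range $2n\ge3(k+1)$, the existence of such a map is also sufficient. This theorem of Weber \cite{Weber} extends work of van Kampen, Shapiro, Wu and Haefliger. Outside that range the criterion fails, for every $n\ge\max(4,k)$ \cite{FKT,SSS}. Arone and Krushkal \cite{AK} obtained further obstructions from configurations of more than two points. To our knowledge, no criterion of this kind has been shown to be sufficient for general complexes beyond the metastable range. We prove that the configuration category gives one in all codimensions $\ge3$.

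\begin{mainthm}\label{thm:main}
A finite simplicial complex $K$ of dimension $\le n-3$ admits a piecewise linear embedding in $\RR^n$ if and only if there is a derived map
\[ \config(K)\lra\config(\RR^n) \]
over $\fin$.
\end{mainthm}

There is an operadic formulation. In section~\ref{sec-boxes} we define a discrete colored operad $\sB_K$ which records how small neighborhoods of points of $K$ can be placed disjointly inside larger ones. Write $\EE_n$ for the operad of little $n$-disks.

\begin{mainthm}\label{thm:operad}
A finite simplicial complex $K$ of dimension $\le n-3$ admits a piecewise linear embedding in $\RR^n$ if and only if there is a derived map of operads $\sB_K\to\EE_n$.
\end{mainthm}

The closest earlier results concern manifolds. Embedding calculus \cite{GW,GK} was related to configuration categories in \cite{BW18}. The torus trick of Boavida de Brito and Weiss \cite{BWtorus} and the topological convergence theorem of Krannich and Kupers \cite{KK} give the manifold case of theorem~\ref{thm:main}, with locally flat embeddings and for $n\ge5$. They even describe the whole space of embeddings. Our theorems concern existence only, but allow arbitrary singularities.

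The new difficulty is at the singular points. Near a point with link $L$, an embedding is the cone on an embedding of $L$ in a sphere. A map of configuration categories gives only a formal map from $L\times\RR$ to a sphere times $\RR$, compatible with stacking in the $\RR$ direction. We show that after multiplication by a circle, the line and the circle can be exchanged. The formal map then becomes a product with $\RR$, and smooth embedding calculus realizes it. Doing this once for each simplex leads to an embedding $K\times\RR^r\to\RR^n\times\RR^r$ which moves the second coordinate by a bounded amount. Finally we remove the factor $\RR^r$ by taking a cone, applying Bryant's approximation theorem, and passing to links. Exchanging a line for a circle is an old device, going back to Mather \cite{Mather}. Tori also appear in \cite{BWtorus}, where finite covers are used to make maps small.

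Categories, operads and (co)limits are understood in the $\infty$-categorical sense. Throughout, $\dim K\le n-3$, $\RR_+=(0,\infty)$, and $T^r$ is the $r$-torus.

\section{Boxes in a simplex}\label{sec-boxes}

Let $V$ be a finite set containing the vertices of $K$ and at least one more element. We view $K$ as a union of faces of the simplex
\[ \Delta=\{x\in[0,\infty)^V \mid \rho(x)=1\}, \]
where $\rho$ always denotes the sum of the coordinates. For $\sigma\subset V$ put $Y_\sigma=[0,\infty)^{V\smin\sigma}$. For nonempty $\sigma$, let $\sigma^\circ\subset\Delta$ be the open face and let $\st(\sigma)\subset\Delta$ be the set where $x_v>0$ for all $v\in\sigma$. Division by $\sum_{v\in\sigma}x_v$ gives a diffeomorphism
\begin{equation}\label{eqn-chart}
\st(\sigma)\cong\sigma^\circ\times Y_\sigma .
\end{equation}

\begin{defn}
A \emph{box} of \emph{type} $\sigma$ is a subset of $\st(\sigma)$ of the form $I\times\prod_{v\notin\sigma}[0,a_v)$, where $I\subset\sigma^\circ$ is an open ball and $a_v>0$. The colors of the operad $\sB_K$ are the boxes which meet $K$, together with $\Delta$ itself. There is exactly one operation from $(B_1,\dots,B_j)$ to $B$ if the $B_i$ are pairwise disjoint and contained in $B$, and there is none otherwise. We allow $j=0$.
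\end{defn}

Boxes are convex and form a basis of $\Delta$. A box $B$ of type $\sigma$ meets $K$ if and only if $\sigma$ is a simplex of $K$. In that case $B\cap K$ is star-shaped about every point of $B\cap\sigma^\circ$.

Let $\disk_d$ be the category of finite disjoint unions of copies of $\RR^d$ and smooth embeddings, symmetric monoidal under disjoint union. Let $\EE_d^O$ be its full suboperad on the object $\RR^d$. Then $\EE_d$ is the fiber of the map from $\EE_d^O$ to the cocartesian operad on $BO(d)$. A map from a unital operad to a cocartesian operad is the same as a functor on categories of unary operations \cite[\S2.4.3]{HA}. Hence
\begin{equation}\label{eqn-orbits}
\map(\sO,\EE_d^O)\simeq\map(\sO,\EE_d)_{hO(d)}
\end{equation}
for every unital operad $\sO$ whose category of unary operations is weakly contractible. This applies to $\EE_m$, and to $\sB_K$, where $\Delta$ is a terminal object.

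\begin{prop}\label{prop-operad}
A derived map $\config(K)\to\config(\RR^n)$ over $\fin$ gives rise to a map of operads $\sB_K\to\EE_n$.
\end{prop}

\begin{proof}
Let $\sP$ be the category of finite sequences of pairwise disjoint boxes meeting $K$, with one morphism for each inclusion of their unions. Index sets define a functor $\sP\to\fin$. In each such box $B$, of type $\sigma$, choose a point $x_B\in B\cap\sigma^\circ$.

Define a topologically enriched category $\sP'$ over $\sP$ with the same objects. A morphism over $(B_i)\to(B'_l)$, with index map $f$, is a morphism $(f,H)$ in $\config(K)$ from $(x_{B_i})$ to $y=(x_{B'_l})$ such that the $i$-th coordinate of $H$ stays in $B'_{f(i)}$. The space of these is contractible. Indeed, reparameterize $H$ over $[0,1]$ and apply in succession the two homotopies
\[ (1-\lambda t)H_t+\lambda t\cdot yf,\qquad (1-t)H_{(1-\lambda)t}+t\cdot yf\qquad(0\le\lambda\le1). \]
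They stay in the prescribed sets, they preserve the condition on coordinates that have met, and they end at the straight path. So $\sP'\to\sP$ is a degreewise weak equivalence on nerves, and we obtain a derived map $\sP\to\config(K)\to\config(\RR^n)$ over $\fin$.

The last term presents the category $(\disk_n)_{/\RR^n}$, with $\pi_0$ as its functor to $\fin$ \cite[\S3]{BW18}. Adjoin a terminal object $\Delta$ to $\sP$, lying over a one-point set. We obtain a functor $\Phi\co\sP^\triangleright\to\disk_n$ over $\fin$ with $\Phi(\Delta)=\RR^n$.

It remains to see that $\Phi$ comes from a map of operads; compare \cite[\S7]{BW18} for the case of one color. We use the model of operads as Segal presheaves on level trees \cite{Barwick,CHH}. A level tree is a string $J_0\to\dots\to J_p$ of finite sets with $J_p$ a point. The value of a unital operad on it is the space of lifts of that string to the monoidal envelope. The presheaf structure is given by the simplicial operators and, for passage to subtrees, by cartesian lifts of injections. For $\sB_K$ the lifts of a level tree are strings in $\sP^\triangleright$, and for $\EE_n^O$ they are strings in $\disk_n$. Every morphism of $\disk_n$ over an injection is cartesian, so $\Phi$ preserves cartesian lifts of injections. It therefore induces a map of presheaves $\sB_K\to\EE_n^O$. Now use \eqref{eqn-orbits}.
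\end{proof}

\section{Presheaves and factorization algebras}\label{sec-presheaves}

Let $\sC_d$ be the category of presheaves of spaces on $\disk_d$, with the Day convolution $\otimes$. A smooth $d$-manifold $M$ determines the presheaf $[M]=\emb(-,M)$. If $M$ has a boundary, we use its interior here.

\begin{lem}\label{lem-descent}
Let $i\mapsto U_i$ be an order preserving map from a poset to the open subsets of $M$. Suppose that for each finite $S\subset M$ the poset of those $i$ with $S\subset U_i$ is weakly contractible. Then $\operatorname{colim}_i\,[U_i]\simeq[M]$.
\end{lem}

\begin{proof}
The value of $[M]$ on $j$ disks is naturally equivalent to the space of configurations of $j$ points with tangent frames. Apply \cite[Theorem A.3.1]{HA} to that space.
\end{proof}

In particular $[M]\otimes[M']\simeq[M\sqcup M']$. Let $\sS_d\subset\sC_d$ be generated by $\disk_d$ under sifted colimits. This is the free sifted cocompletion of $\disk_d$. It is closed under $\otimes$, and it contains each $[M]$ because $(\disk_d)_{/M}$ is sifted \cite[\S5.5.2]{HA}.

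The product of disks extends to a pairing
\[ \times\co\sC_d\times\sC_m\lra\sC_{d+m} \]
which preserves colimits in each variable. Products of disks distribute over disjoint unions. By the universal properties, the restriction to $\sS_d\times\sS_m\to\sS_{d+m}$ is symmetric monoidal in each variable, and $-\times[N]$ is symmetric monoidal on all of $\sC_d$. Lemma~\ref{lem-descent}, applied to products of finite unions of disks, gives
\begin{equation}\label{eqn-product}
[M]\times[N]\simeq[M\times N].
\end{equation}
This is the counterpart for presheaves of the product theorem of \cite{BWprod}; see also \cite{DHK}. We write $X\times N$ for $X\times[N]$. All of this holds equally for framed manifolds, with notation $\disk_d^\fr$ and $\sS_d^\fr$.

\begin{defn}
A compact smooth manifold $P$ is \emph{thin} if $\dim P\ge6$ and the inclusion $\partial P\to P$ is $2$-connected.
\end{defn}

\begin{thm}[Goodwillie, Klein, Weiss]\label{thm-conv}
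If $P$ is thin and $N$ is a smooth manifold without boundary of the same dimension, then
\[ \emb(\operatorname{int}P,N)\lra\map([P],[N]) \]
is a weak equivalence.
\end{thm}

Indeed, $P$ has a handle decomposition with handles of index $\le\dim P-3$ by \cite[Theorem 3]{Wall}. So the embedding calculus tower converges \cite{GW,GK}, and its limit is the space on the right \cite{BW13}. Pushing in a collar, we can represent each map $[P]\to[N]$ by an embedding of $P$ itself.

\medskip
Let $X$ be a smooth manifold with corners, stratified by its faces. An open subset is \emph{basic} if it is diffeomorphic to some $\RR^i\times[0,\infty)^j$. Its \emph{type} is the deepest stratum which it meets. Write $\fact(X)$ for the category of constructible factorization algebras on $X$ with values in $\sC_d$ \cite{AFT}. We need four facts. The first three are due to Karlsson, Scheimbauer and Walde \cite{KSW}, building on \cite{AFT}. The fourth is the additivity theorem of Carmona and \v Svraka \cite{CS}.

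\begin{itemize}
\item[(F1)] Fix a basis of $X$ consisting of basic open sets. Then $\fact(X)$ is equivalent to the category of those algebras over the operad of disjoint inclusions of basis elements which invert the inclusions between sets of the same type. The value on an open set $O$ is the colimit of the values on finite disjoint unions of basis elements in $O$.
\item[(F2)] The categories $\fact(O)$, for open $O\subset X$, form a sheaf on $X$.
\item[(F3)] For an orthant $Y=[0,\infty)^j$ with $j\ge1$, restriction and pushforward along $\rho$ give an equivalence
\[ \fact(Y)\simeq\fact(Y\smin0)\times_{\fact(\RR_+)}\fact([0,\infty)). \]
An object of $\fact(\RR_+)$ is an associative algebra. An extension of it to $[0,\infty)$ is a module over that algebra, with a map to it from the monoidal unit.
\item[(F4)] Evaluation on products identifies $\fact(\RR^m\times Y)$ with the category of $\EE_m$-algebras in $\fact(Y)$, for every manifold with corners $Y$.
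\end{itemize}

Tensor products and sifted colimits in $\fact(X)$ are computed on basic open sets. We write $\fact(X;\sS_d)$ for the full subcategory of objects whose values on basic open sets lie in $\sS_d$. The pairing $\times$ can be applied valuewise.

A continuous map $p\co W\to X$ from a smooth manifold gives a prefactorization algebra
\[ [W/X]\co\ O\mapsto[p^{-1}(O)]. \]
By lemma~\ref{lem-descent} it satisfies the colimit formula in (F1). So it belongs to $\fact(X;\sS_d)$ as soon as it inverts the inclusions between sets of the same type in one basis.

\medskip
From now on we fix a map of operads $\sB_K\to\EE_n$. It assigns a disk to each box meeting $K$. Assign the empty manifold to the other boxes, and disregard them when they occur as inputs. Every embedding $\RR^n\to\RR^n$ is an equivalence in $\disk_n$, so by (F1) we have defined an object
\[ F\in\fact(\Delta;\sS_n). \]
The operations of $\sB_K$ with output $\Delta$ provide a map
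\begin{equation}\label{eqn-global}
F(\Delta)\lra[\RR^n].
\end{equation}
Its restriction to $F(B)$ is an equivalence for each box $B$ meeting $K$.

\section{Trading lines for circles}\label{sec-trade}

In this section $\sD_d$ stands for $\sS_d$ or for $\fact(Y;\sS_d)$. If $B$ is an object of $\sD_{d-m}$, then $B\times\RR^m$ is an $\EE_m$-algebra in $\sD_d$. Products with a torus make every $\EE_m$-algebra take this form.

\begin{lem}\label{lem-trade}
For an $\EE_m$-algebra $A$ in $\sD_d$, let $H(A)\in\sD_d$ be its factorization homology over $T^m$. There are natural equivalences
\[ \theta_A\co A\times T^m\simeq H(A)\times\RR^m\qquad\textup{and}\qquad H(B\times\RR^m)\simeq B\times T^m. \]
The first is an equivalence of $\EE_m$-algebras in $\sD_{d+m}$. Under the second, $\theta_{B\times\RR^m}$ is the interchange of the factors $\RR^m$ and $T^m$. They are compatible with restriction to open subsets of $Y$, and with evaluation on basic ones.
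\end{lem}

\begin{proof}
View $A$ as a symmetric monoidal functor $\sS_m^\fr\to\sD_d$ which preserves sifted colimits, so that $H(A)=A(T^m)$. The functor $(U,U')\mapsto A(U)\times U'$ on $\disk_m^\fr\times\disk_m^\fr$ is symmetric monoidal in each variable. By the additivity theorem $\EE_m\otimes\EE_m\simeq\EE_{2m}$ \cite{Dunn}, \cite[\S5.1.2]{HA}, it is the restriction along the product of a unique symmetric monoidal functor on $\disk_{2m}^\fr$. Extend that to a functor $\mathbf A$ on $\sS_{2m}^\fr$ preserving sifted colimits. The universal property and \eqref{eqn-product} give
\[ \mathbf A(N\times N')\simeq A(N)\times N' \]
for framed $m$-manifolds $N$ and $N'$, symmetric monoidally in each variable. Thus, as $\EE_m$-algebras,
\[ \mathbf A(\RR^m\times T^m)\simeq A\times T^m,\qquad \mathbf A(T^m\times\RR^m)\simeq H(A)\times\RR^m. \]

Consider the diffeomorphism $\kappa\co U\times T^m\to T^m\times U$ given by $\kappa(u,z)=(-z,u)$. It is natural and symmetric monoidal in $U\in\disk_m^\fr$. It changes the framing by a constant matrix $J\in SO(2m)$. The group $O(2m)$ acts on the symmetric monoidal category of framed $2m$-manifolds by change of framing, over the category of unframed ones. A path from the identity to $J$ therefore lifts $\kappa$ to an equivalence $\RR^m\times T^m\simeq T^m\times\RR^m$ of $\EE_m$-algebras in framed manifolds. Fix such a path and put $\theta_A=\mathbf A(\kappa)$.

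If $A=B\times\RR^m$, then $A(N)\simeq B\times N$, and $\mathbf A(N)\simeq B\times N$ by the uniqueness of $\mathbf A$. These functors ignore the framing, so $\theta_A=B\times\kappa$. Compose the identification $A(T^m)\simeq B\times T^m$ with inversion in $T^m$. Then $\theta_A$ becomes the interchange. The last statement holds because restriction and evaluation commute with $\otimes$, with $\times$ and with sifted colimits.
\end{proof}

\begin{cor}\label{cor-trade}
Let $P$ be thin, let $Q$ be a manifold without boundary of the same dimension, and let $\alpha\co[P]\times\RR\to[Q]\times\RR$ be a map of associative algebras. Then there is a smooth embedding $e\co P\times S^1\to Q\times S^1$ such that $\alpha\times S^1$ and $e\times\RR$ are homotopic as maps of algebras, after interchanging $\RR$ and $S^1$.
\end{cor}

\begin{proof}
By lemma~\ref{lem-trade} with $m=1$, the interchange identifies $\alpha\times S^1$ with $H(\alpha)\times\RR$, where $H(\alpha)\co[P\times S^1]\to[Q\times S^1]$. Since $P\times S^1$ is thin, theorem~\ref{thm-conv} represents $H(\alpha)$ by an embedding.
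\end{proof}

\section{Blocks}\label{sec-blocks}

Let $c\ge3$ and $r\ge6$, and put $Q=S^{c-1}\times T^r$. Write points of $\RR^c\times T^r$ as $(y,z)$. A subset is \emph{star-shaped} if it contains a neighborhood of $0\times T^r$ and is carried into itself by $(y,z)\mapsto(\lambda y,z)$ for $0\le\lambda\le1$. Radial compression shows that the inclusion of a star-shaped open set in $\RR^c\times T^r$ is an isotopy equivalence.

Fix a smooth function $h\co[0,\infty)\to[0,\infty)$ which vanishes on $[0,1]$, maps $(1,\infty)$ diffeomorphically to $\RR_+$, and equals $\exp(-e^{1/(t-1)})$ for $t>1$ near $1$. The function $h/h'$ extends smoothly by zero over $[0,1]$. So there is a smooth radial action of $\RR_+$ on $\RR^c\times T^r$, trivial where $\|y\|\le1$, for which the map
\[ \RR^c\times T^r\lra[0,\infty),\qquad(y,z)\mapsto h(\|y\|) \]
is equivariant. The preimage of $\RR_+$ is $Q\times\RR_+$. The associated factorization algebra on $[0,\infty)$ makes $[\RR^c\times T^r]$ a module over $[Q]\times\RR$. We call this the \emph{standard} module.

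The next lemma is related to the Alexander trick for configuration categories \cite{BW18} and to the use of centralizers in \cite{KK}.

\begin{lem}\label{lem-end}
Let $A$ be an associative algebra in $\sC_{c+r}$ with $A(\emptyset)$ contractible. Every $A$-module structure on $[\RR^c\times T^r]$ is the restriction of the standard one along some algebra map $A\to[Q]\times\RR$.
\end{lem}

\begin{proof}
Write $M=\RR^c\times T^r$. A module structure is an algebra map from $A$ to the internal endomorphism object $\End([M])$ \cite[\S4.7.1]{HA}. For $U$ in $\disk_{c+r}$, the manifold $U\sqcup M$ is the interior of a thin one. So theorem~\ref{thm-conv} gives
\[ \End([M])(U)=\map([U\sqcup M],[M])\simeq\emb(U\sqcup M,M). \]

Evaluation at $\emptyset$ is a symmetric monoidal functor from $\sC_{c+r}$ to spaces. Its right adjoint forms constant presheaves. Let $E$ be the fiber, over the identity element, of the resulting algebra map from $\End([M])$ to the constant presheaf with value $\emb(M,M)$. Since $A(\emptyset)$ is the initial algebra in spaces, every algebra map $A\to\End([M])$ lifts uniquely to $E$.

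In particular the standard module gives an algebra map $[Q]\times\RR\to E$. Now $E(U)$ is the homotopy fiber of
\[ \emb(U\sqcup M,M)\lra\emb(M,M) \]
over the identity, or equivalently over a radial embedding of $M$ into the unit disk bundle. By isotopy extension, this fiber is the space of embeddings of $U$ in the complement $Q\times\RR_+$ of that disk bundle. So $[Q]\times\RR\to E$ is an equivalence.
\end{proof}

\begin{defn}
Let $P\subset Q$ be a compact smooth submanifold of codimension zero, possibly empty. The \emph{block} on $P$ is the manifold with boundary $B(P)\subset\RR^c\times T^r$ obtained from
\[ \{(y,z)\mid\|y\|\le\tfrac12\}\ \cup\ \{(tu,z)\mid(u,z)\in P,\ t\ge\tfrac12\} \]
by rounding the corner. We do this by adding points with $\|y\|<\frac34$, in such a way that the result is star-shaped.
\end{defn}

The block inherits the $\RR_+$-action and the map to $[0,\infty)$. The preimage of $\RR_+$ is $P\times\RR_+$.

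\begin{lem}\label{lem-block}
If $\partial P\to P$ is $2$-connected, then so is $\partial B(P)\to B(P)$.
\end{lem}

\begin{proof}
Up to homotopy equivalence the map is the composite $Q\smin\operatorname{int}P\to Q\to T^r$. The first arrow is a cobase change of $\partial P\to P$. The second has fiber $S^{c-1}$, and $c\ge3$.
\end{proof}

\begin{prop}\label{prop-module}
Let $P$ be thin, of dimension $c+r-1$. Let $G$ be an extension of the algebra $[P]\times\RR_+$ to $[0,\infty)$ whose underlying module is equivalent, as a presheaf, to $[\RR^c\times T^r]$. Then there is an embedding $e\co P\times S^1\to S^{c-1}\times T^{r+1}$ such that
\[ G\times S^1\simeq\big[B(e(P\times S^1))\,/\,[0,\infty)\big] \]
as extensions of $[P\times S^1]\times\RR_+$.
\end{prop}

\begin{proof}
The space of maps from the monoidal unit to the presheaf of a manifold is contractible, so by (F3) we need only compare modules. By lemma~\ref{lem-end}, $G$ is the restriction of the standard module along an algebra map $\alpha\co[P]\times\RR\to[Q]\times\RR$. Choose $e$ as in corollary~\ref{cor-trade}. Then $G\times S^1$ is the restriction of the standard module $[\RR^c\times T^{r+1}]$ along $e\times\RR$.

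The inclusion of the block in $\RR^c\times T^{r+1}$ is a map over $[0,\infty)$ which equals $e\times\RR_+$ over $\RR_+$. It induces a module map from the block to the same restricted module. This is an equivalence because the interior of the block is star-shaped.
\end{proof}

\section{Thickenings}\label{sec-thick}

We now replace $F$, one simplex at a time, by a manifold made of blocks. Let $\sU$ be a set of nonempty subsets of $V$ which is closed under taking supersets and contains all those that are not simplices of $K$. Put $O_\sU=\bigcup_{\tau\in\sU}\st(\tau)$. The group $\RR_+$ acts on orthants by scalar multiplication, and diagonally on products.

A \emph{system} of rank $r\ge6$ over $\sU$ consists of the following data.
\begin{itemize}
\item[-] For each $\tau\in\sU$, a smooth manifold with boundary $W_\tau$ of dimension $n+r-\dim\tau$, with a smooth $\RR_+$-action and a proper, smooth, equivariant map $p_\tau\co W_\tau\to Y_\tau$.
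\item[-] For $\tau\subset\tau'$ in $\sU$, an equivariant diffeomorphism
\[ p_\tau^{-1}\big(\RR_+^{\tau'\smin\tau}\times Y_{\tau'}\big)\cong\RR_+^{\tau'\smin\tau}\times W_{\tau'} \]
over $\RR_+^{\tau'\smin\tau}\times Y_{\tau'}$. These are required to be compatible for $\tau\subset\tau'\subset\tau''$.
\end{itemize}

Suppose that all strict supersets of $\sigma$ belong to $\sU$; here $\sigma$ may be empty. The manifolds $\RR_+^{\tau\smin\sigma}\times W_\tau$ for $\tau\supsetneq\sigma$ glue to a manifold $W_\sigma^\circ$ with a proper equivariant map $p$ to $Y_\sigma\smin0$. The function $\rho p$ is equivariant, hence a submersion, also on the boundary. So the \emph{link}
\[ P_\sigma=(\rho p)^{-1}(1) \]
is a compact manifold with boundary, and the action identifies $W_\sigma^\circ$ with $P_\sigma\times\RR_+$. If $\sigma\in\sU$, then $W_\sigma^\circ=p_\sigma^{-1}(Y_\sigma\smin0)$.

\begin{defn}\label{defn-thick}
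A system is a \emph{thickening} if the following holds for each $\sigma\in\sU$. If $\sigma$ is not a simplex of $K$, then $W_\sigma$ is empty. Otherwise $W_\sigma$ is the block on a copy of $P_\sigma$ embedded in $S^{c-1}\times T^r$, where $c=n-\dim\sigma$. The action is that of the block, and $p_\sigma$ is the extension by zero of $p\co P_\sigma\times\RR_+\to Y_\sigma\smin0$.
\end{defn}

Note that $c\ge3$. The extension by zero is smooth, because it is the product of $h(\|y\|)$ with a smooth function on $P_\sigma$. Multiplying all $W_\tau$ by a circle gives a thickening of rank $r+1$.

Glue the manifolds $\RR_+^\tau\times W_\tau$ for all $\tau\in\sU$, and divide by $\RR_+$. The result is the \emph{total space} $W\to O_\sU$, of dimension $n+r$. In the chart \eqref{eqn-chart}, its part over $\st(\sigma)$ is $\sigma^\circ\times W_\sigma$ if $\sigma\in\sU$. If $\sigma\ne\emptyset$ is maximal among the sets not in $\sU$, then
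\begin{equation}\label{eqn-overlap}
O_\sU\cap\st(\sigma)=\sigma^\circ\times(Y_\sigma\smin0),
\end{equation}
and the part of $W$ over this set is $\sigma^\circ\times W_\sigma^\circ$. If $\sU$ contains all nonempty subsets of $V$, then $W=P_\emptyset$.

\begin{lem}\label{lem-thin}
In a thickening, the link $P_\sigma$ is thin whenever it is defined and $\sigma$ is empty or a simplex of $K$. The prefactorization algebras $[W/O_\sU]$, $[W_\sigma/Y_\sigma]$ and $[W_\sigma^\circ/(Y_\sigma\smin0)]$ are constructible.
\end{lem}

\begin{proof}
The dimension of $P_\sigma$ is at least $r+2$. The open sets $\{x_v>0\}$, for $v\notin\sigma$, cover $P_\sigma$. Each of their intersections is the product of a euclidean space with some $W_\tau$, where $\tau\supsetneq\sigma$. By downward induction and lemma~\ref{lem-block}, each $\partial W_\tau\to W_\tau$ is $2$-connected. A homotopy colimit of $2$-connected maps is $2$-connected, so $P_\sigma$ is thin.

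Near a point of the stratum indexed by $\tau$, each of the three maps is the product of $p_\tau$ with a euclidean space. Use the basis consisting of products of a ball with a set $\prod[0,a_v)\subset Y_\tau$. The preimage of $\prod[0,a_v)$ under $p_\tau$ is empty if $\tau$ is not a simplex of $K$, and is star-shaped otherwise. So inclusions between sets of the same type induce isotopy equivalences.
\end{proof}

\begin{prop}\label{prop-realize}
For every $\sU$ there is a thickening over $\sU$, of some rank $r$, with an equivalence
\[ u\co(F\times T^r)|_{O_\sU}\simeq[W/O_\sU] \]
in $\fact(O_\sU)$.
\end{prop}

\begin{proof}
If $\sU$ contains no simplex of $K$, take the empty thickening of rank $6$. For the induction step, suppose that we have a thickening and an equivalence $u$ for $\sU$. Let $\sigma\ne\emptyset$ be maximal among the sets not in $\sU$. It is a simplex of $K$. Put $m=\dim\sigma$, $c=n-m$ and $Y=Y_\sigma$, and identify $\sigma^\circ$ with $\RR^m$.

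\smallskip
\emph{Step 1: the directions along $\sigma$.} By (F4), the restriction of $F\times T^r$ to $\st(\sigma)=\RR^m\times Y$ is an $\EE_m$-algebra $A$ in $\fact(Y;\sS_{n+r})$. By \eqref{eqn-overlap}, $u$ restricts to an equivalence of $\EE_m$-algebras
\[ u_\sigma\co A|_{Y\smin0}\simeq[W_\sigma^\circ/(Y\smin0)]\times\RR^m. \]
Lemma~\ref{lem-trade} gives an object $H(A)$ of $\fact(Y;\sS_{n+r})$ and an equivalence
\[ H(u_\sigma)\co H(A)|_{Y\smin0}\simeq[W_\sigma^\circ\times T^m/(Y\smin0)]. \]

We determine the value of $H(A)$ on a basic neighborhood of $0$. The value of $A$ there is $D\times T^r$, where $D$ is an $\EE_m$-algebra in $\disk_n$ with underlying object $\RR^n$. The space $\map(\EE_m,\EE_n)$ is connected, since $n-m\ge3$; this is a result of G\"oppl and Weiss \cite{GoW}. By \eqref{eqn-orbits}, $D$ is therefore equivalent to the algebra $\RR^c\times\RR^m$. So the value of $H(A)$ is $[\RR^c\times T^{r+m}]$.

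\smallskip
\emph{Step 2: the radial direction.} The pushforward $G=\rho_*H(A)$ is a factorization algebra on $[0,\infty)$. Its restriction to $\RR_+$ is identified by $H(u_\sigma)$ with $[P_\sigma\times T^m]\times\RR_+$. Its underlying module is $[\RR^c\times T^{r+m}]$, and $P_\sigma\times T^m$ is thin by lemma~\ref{lem-thin}. Proposition~\ref{prop-module} provides an embedding
\[ e\co P_\sigma\times T^{m+1}\lra S^{c-1}\times T^{r+m+1}. \]
Multiply the given thickening by $T^{m+1}$, and let $W_\sigma$ be the block on the image of $e$. This defines a thickening over $\sU\cup\{\sigma\}$ of rank $r+m+1$. By proposition~\ref{prop-module} and (F3), there is an equivalence
\[ g\co H(A)\times S^1\simeq[W_\sigma/Y] \]
which restricts to $H(u_\sigma)\times S^1$ over $Y\smin0$.

\smallskip
\emph{Step 3: gluing.} Form the composite
\[ A\times T^m\times S^1\xrightarrow{\ \theta_A\times S^1\ }H(A)\times\RR^m\times S^1\xrightarrow{\ g\times\RR^m\ }[W_\sigma/Y]\times\RR^m, \]
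where interchanges of factors are suppressed. By (F4), this is an equivalence over $\st(\sigma)$ between $F\times T^{r+m+1}$ and the factorization algebra of the new total space. Restrict it to $Y\smin0$. The naturality of $\theta$ gives
\[ (H(u_\sigma)\times\RR^m)\circ\theta_A\ \simeq\ \theta_{[W_\sigma^\circ/(Y\smin0)]\times\RR^m}\circ(u_\sigma\times T^m), \]
and the $\theta$ on the right is the interchange, by lemma~\ref{lem-trade}. So our equivalence agrees with $u\times T^{m+1}$ over $O_\sU\cap\st(\sigma)$. By (F2) the two glue to an equivalence over $O_\sU\cup\st(\sigma)$.
\end{proof}

\begin{cor}\label{cor-embed}
There are a thickening over all nonempty subsets of $V$, of some rank $r$, and a smooth embedding $\iota\co W\to\RR^n\times T^r$ of its total space. For each simplex $\sigma$ of $K$, the restriction of $\iota$ to $\sigma^\circ\times W_\sigma$ is a homotopy equivalence.
\end{cor}

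\begin{proof}
Evaluating proposition~\ref{prop-realize} on $\Delta$ and using \eqref{eqn-global}, we obtain a map
\[ [W]\simeq F(\Delta)\times T^r\lra[\RR^n\times T^r]. \]
Since $W=P_\emptyset$ is thin, this is represented by an embedding $\iota$. The restriction of $\iota$ to the preimage of a box of type $\sigma$ induces an equivalence of presheaves. Evaluation on one disk shows that it is a homotopy equivalence. The inclusion of that preimage in $\sigma^\circ\times W_\sigma$ is a homotopy equivalence too.
\end{proof}

\section{Spines}\label{sec-spines}

A map $X\times\RR^r\to Z\times\RR^r$ is \emph{bounded} if it changes the $\RR^r$ coordinate by a bounded amount. For compact $X$, let $cX$ be the closed cone, with points $sx$ for $0\le s\le1$ and apex $0$. The following is a form of the Alexander trick.

\begin{lem}\label{lem-cone}
A bounded continuous injection $j=(a,b)\co X\times\RR^r\to S^{q-1}\times\RR^r$ extends to a bounded continuous injection $cX\times\RR^r\to D^q\times\RR^r$, which takes only $X\times\RR^r$ to the boundary.
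\end{lem}

\begin{proof}
Send $(0,z)$ to $(0,z)$, and for $s>0$ send $(sx,z)$ to
\[ \big(s\,a(x,z/s),\ s\,b(x,z/s)\big). \]
If $\|b(x,z)-z\|\le C$ everywhere, then $\|s\,b(x,z/s)-z\|\le sC$. So the extension is bounded, and continuous at $s=0$. The norm of the first coordinate determines $s$, and for fixed $s$ injectivity follows from that of $j$.
\end{proof}

\begin{prop}\label{prop-spine}
For some $r$ there is a bounded continuous injection $K\times\RR^r\to\RR^n\times\RR^r$.
\end{prop}

\begin{proof}
Take $W$ and $\iota$ from corollary~\ref{cor-embed}. Let $\widetilde W\subset\RR^n\times\RR^r$ be the preimage of $\iota(W)$, and use tildes for the induced coverings of subsets of $W$. Boundedness of maps to $\widetilde W$ refers to the coordinate $w\co\widetilde W\to\RR^r$.

\smallskip
\emph{Dual cells.} Use the $\RR_+$-action to identify $W$ with the part of $W_\emptyset^\circ$ on which $\max_v x_v=1$. For nonempty $\sigma$, let $D_\sigma\subset W$ be the compact subset where $x_v=1$ for all $v\in\sigma$. It is a copy of $p_\sigma^{-1}([0,1]^{V\smin\sigma})\subset W_\sigma$. Similarly put
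\[ X_\sigma=\{x\in[0,1]^V\mid x_v=1\textup{ for }v\in\sigma,\textup{ and the support of $x$ is a simplex of }K\}. \]
Both $D_\sigma$ and $X_\sigma$ are empty unless $\sigma$ is a simplex of $K$. We have
\[ D_\sigma\cap D_\tau=D_{\sigma\cup\tau},\qquad X_\sigma\cap X_\tau=X_{\sigma\cup\tau}, \]
and the union of the $X_\sigma$ is homeomorphic to $K$ by radial projection. Write $D'_\sigma$ and $X'_\sigma$ for the unions of the $D_\tau$ and the $X_\tau$ with $\tau\supsetneq\sigma$.

For a simplex $\sigma$ of $K$, the space $X_\sigma$ is the cone on $X'_\sigma$. Inside the block $W_\sigma\subset\RR^c\times T^r$ we have
\[ D'_\sigma=\{(R(a,z)\,a,\ z)\mid(a,z)\in P_\sigma\} \]
for a continuous function $R>1$ on $P_\sigma$. The set $D_\sigma$ is star-shaped. It contains $\{\|y\|\le\frac12\}$ and the radial segments which lead from there to $D'_\sigma$.

\smallskip
\emph{Comparison of coordinates.} There are two maps $D_\sigma\to T^r$, one from the block and one from $\iota$. Both are homotopy equivalences, the second by corollary~\ref{cor-embed}. After changing the torus coordinate of the block by a linear automorphism, we may assume that they are homotopic. Then $\widetilde D_\sigma$ is identified with the preimage of $D_\sigma$ in $\RR^c\times\RR^r$. The resulting coordinate $w_\sigma\co\widetilde D_\sigma\to\RR^r$ is $\ZZ^r$-equivariant, as is $w$. Since $D_\sigma$ is compact, $w_\sigma-w$ is bounded. So boundedness of maps to $\widetilde D_\sigma$ can be tested with either coordinate.

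\smallskip
\emph{Induction.} By downward induction on $\sigma$ we construct bounded continuous injections
\[ j_\sigma\co X_\sigma\times\RR^r\lra\widetilde D_\sigma \]
such that, for $\tau\supset\sigma$, the map $j_\sigma$ extends $j_\tau$ and $j_\sigma^{-1}(\widetilde D_\tau)=X_\tau\times\RR^r$.

The maps $j_\tau$ for $\tau\supsetneq\sigma$ combine to a bounded continuous map $X'_\sigma\times\RR^r\to\widetilde D'_\sigma$. It is injective: if $j_\tau$ and $j_{\tau'}$ take the same value, then that value lies in $\widetilde D_{\tau\cup\tau'}$, so both arguments lie in $X_{\tau\cup\tau'}\times\RR^r$ and are equal. Radial projection turns this map into a bounded injection into $S^{c-1}\times\RR^r$. Divide the cone $X_\sigma$ into an inner cone and an outer collar. On the inner cone use lemma~\ref{lem-cone}, with the disk of radius $\frac12$. On the collar use the radial segments from radius $\frac12$ to $\widetilde D'_\sigma$. This defines $j_\sigma$ with the required properties.

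For the same reason as before, the union of all the $j_\sigma$ is a bounded continuous injection $K\times\RR^r\to\widetilde W\subset\RR^n\times\RR^r$.
\end{proof}

\begin{thm}[Bryant \cite{Bryant}]\label{thm-bryant}
A topological embedding in $\RR^q$ of a compact polyhedron of dimension $\le q-3$ can be approximated by piecewise linear embeddings.
\end{thm}

\begin{proof}[Proof of theorems~\ref{thm:main} and~\ref{thm:operad}]
An embedding of $K$ in $\RR^n$ induces a map of configuration categories. By proposition~\ref{prop-operad}, any derived map of configuration categories gives a map $\sB_K\to\EE_n$. It remains to produce an embedding from a map of operads.

Take the injection of proposition~\ref{prop-spine} and regard $\RR^n$ as a subset of $S^n$. Lemma~\ref{lem-cone} gives a continuous injection $cK\times\RR^r\to\RR^{n+1}\times\RR^r$. It restricts to a topological embedding of the compact polyhedron $cK\times[0,1]^r$, whose codimension is $n-\dim K\ge3$. By theorem~\ref{thm-bryant}, that polyhedron has a piecewise linear embedding in $\RR^{n+r+1}$.

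For any compact polyhedron $L$, the product $cL\times[0,1]$ is piecewise linearly homeomorphic to $c(cL)$. So the $(r+1)$-fold cone on $K$ embeds piecewise linearly in $\RR^{n+r+1}$. If a cone $cL$ embeds piecewise linearly in $\RR^{q+1}$, then taking links at the apex embeds $L$ in $S^q$, and hence in $\RR^q$ if $\dim L<q$. Applying this $r+1$ times, we obtain a piecewise linear embedding of $K$ in $\RR^n$.
\end{proof}

\section{Relations with the deleted product, and two questions}

The part of a map $\config(K)\to\config(\RR^n)$ which lies over the two-point set and its automorphism is an equivariant map from the deleted product of $K$ to $S^{n-1}$. Thus the hypothesis of theorem~\ref{thm:main} refines that of Weber's theorem.

It would not be enough to refine it by larger configurations, of bounded size, and the maps which forget points. The non-embeddable polyhedra of Segal, Skopenkov and Spie\.z \cite{SSS} admit maps to $\RR^n$ with arbitrarily small point preimages. For fixed $s$ and small $\varepsilon$, the spaces of configurations of at most $s$ points are weakly equivalent to their subspaces of $\varepsilon$-separated configurations, by semialgebraic triviality. So these polyhedra pass every test of that kind. The additional information in $\config(K)$ is in the morphisms along which points meet. In our proof they supply the algebra and module structures of sections~\ref{sec-trade} and~\ref{sec-blocks}.

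Two natural questions are not settled here. The first is how many points are needed. The space of configurations of $j$ points in a $k$-dimensional complex has dimension $jk$. The total fiber of the cube of forgetful maps for $j$ points in $\RR^n$ is $(j-1)(n-2)$-connected. This suggests that a map defined on configurations of at most $s$ points always extends when
\[ (s+1)k\le s(n-2)+1. \]
For $s=2$ this is the metastable range.

The second question concerns families. Let $N$ be a piecewise linear manifold with $\dim N\ge\dim K+3$. Is the map from the space of piecewise linear embeddings of $K$ in $N$ to the space of derived maps $\config(K)\to\config(N)$ over $\fin$ a weak equivalence? For $N=\RR^n$, theorem~\ref{thm:main} says that one of these spaces is empty exactly when the other is.

\end{document}
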